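\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\dd}{\,\mathrm dM}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title[Sharp pinching for Einstein five-manifolds]{A sharp curvature pinching theorem\\ for Einstein five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For closed Einstein five-manifolds with $\Ric=4g$, we prove a sharp integral
inequality for the Weyl curvature operator $W$. It implies that if $|W|^2\le18$,
then either $W=0$ and the manifold is a spherical space form, or $|W|^2=18$ and
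the manifold is covered by the Einstein product $\mathbb S^2\times\mathbb S^3$.
This determines the second best Einstein metric in dimension five.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

The Weyl tensor of an Einstein metric satisfies a nonlinear elliptic equation,
much as the second fundamental form of a minimal submanifold satisfies Simons'
equation. When the scalar curvature is positive, this equation prevents the Weyl
tensor from being small unless it vanishes. It is then natural to ask which
Einstein metric comes closest to the round one.

We normalize an Einstein manifold $(M^n,g)$ of positive scalar curvature by
$\Ric=(n-1)g$. Its curvature operator on $\Lambda^2TM$ is then $\mathrm{Id}+W$,
and we use the norm
$$
|W|^2=\tr W^2=\tfrac14\sum_{i,j,k,l}W_{ijkl}^2 .
$$

Isolation theorems for $W$, under pointwise or integral hypotheses, were proved by
Singer \cite{Singer}, Hebey and Vaugon \cite{HV}, Itoh and Satoh \cite{IS},
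Catino \cite{Catino}, Tran \cite{Tran}, and Branca, Catino, Dameno and Mastrolia
\cite{BCDM}. In dimension four the optimal constant is known. The estimate of
Gursky and LeBrun \cite{GL} shows that $\max|W|^2\ge6$ unless $W=0$, and the
Fubini--Study metric attains this value. In higher dimensions one has the
following problem.

\vskip2mm
{\bf Problem:} {\it Among closed Einstein $n$-manifolds with $\Ric=(n-1)g$ and
$W\not\equiv0$, find the least value of $\max|W|^2$ and the metrics that attain it.}
\vskip2mm

Such a metric is called a \emph{second best Einstein metric} in Poljsak's thesis
\cite{Poljsak}. The expected answer is a product of two spheres of nearly equal
dimensions. For $n\ge12$ this would follow from an algebraic conjecture of B\"ohm
and Wilking, and \cite{Poljsak} contains partial results for $n=10,11$.

In dimension five the algebraic approach cannot succeed. An inequality
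$\tr W^3\le C|W|^3$, inserted into the Bochner formula, gives rigidity for
$|W|^2<\tfrac{16}{9C^2}$. The bound $C=8/\sqrt{90}$, valid for all trace-free
symmetric $10\times10$ matrices, gives the threshold $\tfrac52$. The Weyl tensor of
$\mathbb{CP}^2$, extended by zero to $\mathbb R^5$, shows that $C\ge1/\sqrt6$.
So no choice of $C$ gives more than $\tfrac{32}3$. On the other hand, let
$\mathbb S^2\times\mathbb S^3$ carry the product metric whose factors have
curvatures $4$ and $2$. Its Weyl operator $W_0$ has eigenvalues $3,1,-1$ with
multiplicities $1,3,6$, so that
\begin{equation}\label{eqn:1.1}
|W_0|^2=18,\qquad \tr W_0^3=24 .
\end{equation}
Our main theorem closes the interval between $\tfrac{32}3$ and $18$.

\begin{theorem}\label{thm:1.1}
Let $(M^5,g)$ be a connected closed Einstein manifold with $\Ric=4g$. If
$$
|W|^2\le18
$$
everywhere, then either $M^5$ has constant sectional curvature $1$, or
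$|W|^2\equiv18$ and the universal cover of $M^5$ is isometric to the Einstein
product $\mathbb S^2\times\mathbb S^3$.
\end{theorem}

\begin{remark}\label{rem:1.1}
{\rm In scale-invariant form the hypothesis reads
$\sum R_{ijkl}^2\le\tfrac7{25}\tau^2$, where $\tau>0$ is the scalar curvature.
Theorem~\ref{thm:1.1} solves the Problem for $n=5$, which to our knowledge was the
lowest open dimension. Dimensions $n\ge6$ are not treated here.}
\end{remark}

\begin{remark}\label{rem:1.2}
{\rm The strategy comes from the work of Hu, Sun and Yin \cite{HSY} on Lagrangian
submanifolds of the nearly K\"ahler six-sphere. They add to a weighted Simons
identity a second integral identity, obtained by commuting the derivatives of a
tensor quadratic in the second fundamental form, and they estimate the resulting
gradient term by tensor decomposition. Related arguments for minimal submanifolds
appear in \cite{LSY,GJL}. In \cite{HSY} the quadratic tensor is given by the Ricci
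tensor, which is parallel in our setting. We use instead the vector field $\xi$
defined in \eqref{eqn:2.2}, a constant multiple of the Hodge dual of the first
Pontryagin form. It vanishes at $W_0$ and is largest at the Weyl tensor of
$\mathbb{CP}^2$, so it detects the tensor that obstructs the algebraic approach.}
\end{remark}

Theorem~\ref{thm:1.1} follows from an inequality that needs no pinching hypothesis.
The field $\xi$ is defined up to sign when $M^5$ is not oriented, and
$|\xi|\le|W|^2$.

\begin{theorem}\label{thm:1.2}
Every connected closed Einstein manifold $(M^5,g)$ with $\Ric=4g$ satisfies
\begin{equation}\label{eqn:1.2}
\int_M\Big(\frac{|W|}{\sqrt{18}}-1\Big)\Big(|W|^4+\tfrac13|\xi|^2\Big)\dd
\ge\tfrac1{16}\int_M\big|\nabla|W|^2\big|^2\dd .
\end{equation}
Equality holds if and only if the universal cover of $M^5$ is the unit sphere or
the Einstein product $\mathbb S^2\times\mathbb S^3$.
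\end{theorem}

Sect.~\ref{sect:2} describes Weyl tensors as quartic polynomials and gives the two
integral identities. In Sect.~\ref{sect:3} we estimate the derivative of $\xi$ and
combine the identities in Proposition~\ref{prop:3.1}. In Sect.~\ref{sect:4} we prove
a sharp cubic inequality and deduce both theorems.

\section{Preliminaries}\label{sect:2}

From now on $(M^5,g)$ is connected and closed, and $\Ric=4g$. After passing to a
double cover we may assume that it is oriented. We put
$$
s=|W|^2,\qquad T=\nabla W,\qquad T_a=\nabla_{e_a}W,
$$
where $\{e_a\}$ is a local orthonormal frame. The forms $e_a\wedge e_b$ with $a<b$
are orthonormal.

Let $V=\mathbb R^5$, and let $\cW$ be the space of algebraic Weyl tensors on $V$,
viewed as trace-free symmetric endomorphisms of $\Lambda^2V$. We use the
description of $\cW$ by spinors, which is familiar from five-dimensional relativity
\cite{DeSmet}.

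Let $S=\mathbb C^4$ be the spin representation of $\mathrm{Spin}(5)=\mathrm{Sp}(2)$.
Choose a unitary basis $z_1,\dots,z_4$ with weights $(1,0),(-1,0),(0,1),(0,-1)$ in
which the quaternionic structure is $\jmath z_A=\sum_B\epsilon_{AB}z_B$. Here
$\epsilon$ is the skew matrix whose only nonzero entries above the diagonal are
$\epsilon_{12}=\epsilon_{34}=1$. Give the symmetric power $S^d$ the metric of
$S^{\otimes d}$, and write its elements as polynomials in the $z_A$. Thus
$|z^{\mathbf a}|^2=\mathbf a!/d!$. For even $d$, an element fixed by $\jmath$ is
called real. Let $\Gamma_{a,b}$ be the irreducible module of highest weight $(a,b)$.
We need the following standard facts (see \cite{FH} for the representation theory).

\begin{enumerate}
\item[(a)] There is an equivariant isometry of $\Lambda^2V$ onto the real part of
$S^2$. It identifies $\cW$ isometrically with the real part of
$S^4\subset S^2\otimes S^2$. For $\omega,\eta\in\Lambda^2V$ and $W\in\cW$,
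\begin{equation}\label{eqn:2.1}
(W\eta)_{AB}=\sum_{C,D}W_{ABCD}\overline{\eta_{CD}},\qquad
\langle W\omega,\eta\rangle=\langle W,\omega\eta\rangle,
\end{equation}
where $\omega\eta$ is the product of polynomials.
\item[(b)] One has $V\otimes S^4=\Gamma_{5,1}\oplus\Gamma_{4,0}\oplus\Gamma_{3,1}$.
The module $\Gamma_{5,1}$ has dimension $105$ and occurs exactly once in
$S^2\otimes S^4$.
\item[(c)] On an Einstein manifold $T$ is trace-free and satisfies the second
Bianchi identity. Hence it lies in the summand $\Gamma_{5,1}$, whose highest weight
for $\mathrm{SO}(5)$ is $(3,2)$; see \cite{Strichartz}.
\item[(d)] Clifford multiplication assigns to $v\in V$, linearly and equivariantly,
a Hermitian endomorphism $\gamma(v)$ of $S$ that commutes with $\jmath$ and
satisfies $\gamma(v)^2=|v|^2$. The maximal torus fixes exactly one line in $V$. It is
spanned by a unit vector $e$ with $\gamma(e)=\diag(1,1,-1,-1)$.
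\end{enumerate}

Let $X_v$ be the average of the actions of $\gamma(v)$ on the four factors of $S^4$.
Equivalently, $4X_v$ is the derivation of polynomials induced by $\gamma(v)$. It is a
symmetric endomorphism of $\cW$ with operator norm at most $|v|$. Define
$\xi=\xi(W)\in V$ by
\begin{equation}\label{eqn:2.2}
\langle\xi,v\rangle=\langle X_vW,W\rangle,\qquad\text{so that}\quad|\xi|\le|W|^2 .
\end{equation}
The map $v\mapsto X_v$ is $\mathrm{SO}(5)$-equivariant. It therefore defines a
parallel bundle map on $M^5$, whether or not $M^5$ is spin. Writing $X_a=X_{e_a}$ and
using a comma for covariant derivatives, we have
\begin{equation}\label{eqn:2.3}
\xi_{a,b}=2\langle X_aW,T_b\rangle .
\end{equation}
Since $V$ occurs only once in $S^4\otimes S^4$, the field $\xi$ is proportional to
the dual of the Pontryagin form. The proofs do not use this interpretation.

Every two-form can be rotated into the \emph{normal form}
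\begin{equation}\label{eqn:2.4}
\omega=\sqrt{-2}\,h,\qquad h=\alpha z_1z_2+\beta z_3z_4,\qquad \alpha\ge\beta\ge0 .
\end{equation}
We then put $\sigma=|\omega|^2=\alpha^2+\beta^2$. With $N_A=z_A\partial_A$, define the
commuting self-adjoint derivations
\begin{gather*}
n_1=N_1+N_2,\quad n_2=N_3+N_4,\quad m_1=N_1-N_2,\quad m_2=N_3-N_4,\\
\cM=\alpha m_1+\beta m_2,\qquad \cN=\alpha^2n_1+\beta^2n_2 .
\end{gather*}
On $S^4$ we have $n_1+n_2=4$ and $n_1-n_2=4X_e$. Hence
\begin{equation}\label{eqn:2.5}
\cN=2\sigma+2(\alpha^2-\beta^2)X_e\quad\text{on }S^4 .
\end{equation}

\begin{lemma}\label{lem:2.1}
On $M^5$ one has
\begin{equation}\label{eqn:2.6}
\tfrac12\Delta s=|T|^2+8s-6\tr W^3,
\end{equation}
and consequently
\begin{equation}\label{eqn:2.7}
0=\int_M\Big(s|T|^2+\tfrac12|\nabla s|^2+8s^2-6s\tr W^3\Big)\dd .
\end{equation}
\end{lemma}

\begin{proof}
For an Einstein metric with $\Ric=4g$, the Bochner formula for the curvature is
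$\Delta W=8W-2(W^2+W^\#)$, where $W^\#$ is Hamilton's Lie algebra square
\cite{Hamilton,Tran}. In dimension five $\langle W^\#,W\rangle=2\tr W^3$ by
\cite{JP}. This gives \eqref{eqn:2.6}. The cubic term can also be checked directly.
Three elements of $S^4$ can be completely contracted with $\epsilon$ in only one way,
so the term is a constant multiple of $\tr W^3$, and \eqref{eqn:1.1} fixes the
constant. Integrating \eqref{eqn:2.6} against $s$ gives \eqref{eqn:2.7}.
\end{proof}

\begin{lemma}\label{lem:2.2}
The field $\xi$ is divergence-free, and
\begin{equation}\label{eqn:2.8}
0=\int_M\Big(\sum_{a,b}\xi_{a,b}\xi_{b,a}+4|\xi|^2\Big)\dd .
\end{equation}
\end{lemma}

\begin{proof}
The map $T\mapsto\sum_aX_aT_a$ is equivariant from $\Gamma_{5,1}$ to $\Gamma_{4,0}$,
so it vanishes by Schur's lemma. Then \eqref{eqn:2.3} gives $\diver\xi=0$.
Integration by parts and the Ricci identity yield Yano's formula \cite{Yano}
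$$
\int_M\sum_{a,b}\xi_{a,b}\xi_{b,a}\dd=\int_M\big((\diver\xi)^2-\Ric(\xi,\xi)\big)\dd,
$$
and \eqref{eqn:2.8} follows.
\end{proof}

\section{Algebraic estimates and an integral inequality}\label{sect:3}

To combine \eqref{eqn:2.7} and \eqref{eqn:2.8}, we need a lower bound for
$\sum\xi_{a,b}\xi_{b,a}$ in terms of $s|T|^2$. It is essential that $T$ lies in a
single summand of $V\otimes\cW$. Let $\Pi$ be the orthogonal projection onto this
summand $\Gamma_{5,1}$. For $\omega\in\Lambda^2V$ and $W\in\cW$, set
$$
Y(\omega,W)=\sum_{a,b}\omega_{ba}\,e_b\otimes X_aW\in V\otimes\cW .
$$

\begin{lemma}\label{lem:3.1}
For all $\omega$ and $W$,
\begin{equation}\label{eqn:3.1}
|\Pi Y(\omega,W)|^2\le\tfrac34|\omega|^2|W|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We compute the left side in another model of $\Gamma_{5,1}$. Give polynomials the
Hermitian product $(\cdot,\cdot)$ in which monomials are orthogonal and
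$\|z^{\mathbf a}\|^2=\mathbf a!$. Then $\partial_A$ is adjoint to multiplication by
$z_A$, and $\|W\|^2=24|W|^2$ on $S^4$. Extend this product to differential forms with
polynomial coefficients, taking the wedge products of the $dz_A$ to be orthonormal.
The adjoint $d^*$ of $d$ is contraction with the Euler field. On two-forms with
quartic coefficients, $dd^*+d^*d=6$.

Let $Z$ be the space of closed two-forms with quartic coefficients. By the Poincar\'e
lemma, $\dim Z=4\dim S^5-\dim S^6=140$. Put
$\varepsilon=dz_1\wedge dz_2+dz_3\wedge dz_4$. For $\phi\in S^4$, the projection of
$\phi\varepsilon$ onto $Z$ is $\tfrac16dd^*(\phi\varepsilon)$, and its squared norm is
$$
\tfrac16\|d^*(\phi\varepsilon)\|^2=\tfrac16\sum_A\|z_A\phi\|^2=\tfrac43\|\phi\|^2 .
$$
These projections form a copy of $S^4$ in $Z$. Its orthogonal complement $Z_0$ has
dimension $105$ and contains the highest weight vector $z_1^4\,dz_1\wedge dz_3$.
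Thus $Z_0\cong\Gamma_{5,1}$. For
$\zeta=\sum_{A<B}\zeta_{AB}\,dz_A\wedge dz_B\in Z$ we have
$(\zeta,\phi\varepsilon)=(\zeta_{12}+\zeta_{34},\phi)$. Hence the component of $\zeta$
in $Z_0$ has squared norm
\begin{equation}\label{eqn:3.2}
\|\zeta\|^2-\tfrac34\|\zeta_{12}+\zeta_{34}\|^2 .
\end{equation}

Take $\omega$ in the normal form \eqref{eqn:2.4} and let $\zeta=dh\wedge dW$. Then
$\zeta_{12}+\zeta_{34}=-\cM W$. Put
$L=\alpha\partial_1\partial_2+\beta\partial_3\partial_4$. The relations
$[\partial_A,z_B]=\delta_{AB}$ give
\begin{align*}
\sum_{A,B}\|\partial_Ah\,\partial_BW\|^2&=8\sigma\|W\|^2+3(\cN W,W),\\
\sum_{A,B}(\partial_Ah\,\partial_BW,\partial_Bh\,\partial_AW)&=(\cN W,W)+4\|LW\|^2 .
\end{align*}
The difference of these two sums is $\|\zeta\|^2$. So \eqref{eqn:3.2} equals
\begin{equation}\label{eqn:3.3}
E=8\sigma\|W\|^2+2(\cN W,W)-4\|LW\|^2-\tfrac34\|\cM W\|^2 .
\end{equation}

\vskip2mm\noindent
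{\bf Claim 3.1.} $|\Pi Y(\omega,W)|^2=\tfrac1{16}\cdot\tfrac1{24}\,E$.
\vskip2mm

Both $\Pi Y(\omega,W)$ and the $Z_0$-component of $d\omega\wedge dW$ define
equivariant maps from $S^2\otimes S^4$ to a copy of $\Gamma_{5,1}$. By (b) and
Schur's lemma, $|\Pi Y|^2$ is a fixed multiple of $E$. To find the multiple, take
$\alpha=1$, $\beta=0$, and let $W\ne0$ be a real polynomial in $z_3,z_4$ alone. Then
$E=8\|W\|^2=8\cdot24|W|^2$.

In this case $\omega=(e_1\wedge e_2\pm e_3\wedge e_4)/\sqrt2$ for an orthonormal basis
$e_1,\dots,e_4$ of $e^\perp$. For $a\le4$ the isometry $\gamma(e_a)$ interchanges the
two eigenspaces of $\gamma(e)$. The four terms in $X_aW$ are therefore mutually
orthogonal, and $|X_aW|^2=\tfrac14|W|^2$. It follows that
$$
|Y|^2=\tfrac12\sum_{a=1}^4|X_aW|^2=\tfrac12|W|^2 .
$$
Moreover, $\omega\otimes W$ belongs to the irreducible
$\mathrm{Sp}(1)\times\mathrm{Sp}(1)$-module of highest weight $(2,4)$. This module
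does not occur in $\Gamma_{4,0}$ or $\Gamma_{3,1}$, whose weights $(a,b)$ satisfy
$|a|+|b|\le4$. Hence $\Pi Y=Y$, and the claim follows.

It remains to show that $E\le12\sigma\|W\|^2$. For vectors $x,y$ in a Hermitian space,
$$
\|\alpha x+\beta y\|^2=(\alpha^2-\beta^2)(\|x\|^2-\|y\|^2)+\|\beta x+\alpha y\|^2 .
$$
We apply this to $LW$ and to $\cM W$. Since $4N_1N_2=n_1^2-m_1^2$,
$4N_3N_4=n_2^2-m_2^2$ and $n_1^2-n_2^2=16X_e$, we obtain
\begin{align*}
4\|LW\|^2&\ge(\alpha^2-\beta^2)\big((16X_e-m_1^2+m_2^2)W,W\big),\\
\|\cM W\|^2&\ge(\alpha^2-\beta^2)\big((m_1^2-m_2^2)W,W\big).
\end{align*}
Adding these and using \eqref{eqn:2.5} gives
$$
2(\cN W,W)\le4\sigma\|W\|^2+\|LW\|^2+\tfrac14\|\cM W\|^2 .
$$
Thus $E\le12\sigma\|W\|^2$ by \eqref{eqn:3.3}, and Claim 3.1 gives \eqref{eqn:3.1}.
\end{proof}

\begin{lemma}\label{lem:3.2}
At every point of $M^5$,
\begin{equation}\label{eqn:3.4}
\sum_{a,b}\xi_{a,b}\xi_{b,a}\ge-\tfrac32s|T|^2 .
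\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_{ba}=\tfrac12(\xi_{a,b}-\xi_{b,a})$. Splitting $\nabla\xi$ into its
symmetric and skew parts shows that the left side is at least
$-\sum\omega_{ba}^2=-2|\omega|^2$. By \eqref{eqn:2.3}, (c) and Lemma~\ref{lem:3.1},
$$
2|\omega|^2=\sum_{a,b}\omega_{ba}\xi_{a,b}=2\langle T,\Pi Y(\omega,W)\rangle
\le\sqrt{3s}\,|T|\,|\omega| .
$$
Hence $|\omega|^2\le\tfrac34s|T|^2$.
\end{proof}

Now put
\begin{equation}\label{eqn:3.5}
F(W)=8s^2+\tfrac83|\xi|^2-6s\tr W^3 .
\end{equation}

\begin{proposition}\label{prop:3.1}
Every closed Einstein five-manifold with $\Ric=4g$ satisfies
\begin{equation}\label{eqn:3.6}
0\ge\int_M\Big(\tfrac12|\nabla s|^2+F(W)\Big)\dd .
\end{equation}
If equality holds and $\xi\equiv0$, then $s|T|^2\equiv0$.
\end{proposition}

\begin{proof}
The sum of \eqref{eqn:2.7} and $\tfrac23$ times \eqref{eqn:2.8} is
$$
0=\int_M\Big(s|T|^2+\tfrac23\sum_{a,b}\xi_{a,b}\xi_{b,a}
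+\tfrac12|\nabla s|^2+F(W)\Big)\dd .
$$
The first two terms have a nonnegative sum by Lemma~\ref{lem:3.2}. When
$\xi\equiv0$, that sum is $s|T|^2$.
\end{proof}

\section{Proofs of the theorems}\label{sect:4}

Our task is now to bound $F$ from below. The Weyl tensors of
$\mathbb S^2\times\mathbb S^3$ and $\mathbb{CP}^2$ are both squares of quadratic
polynomials. We therefore compare an arbitrary Weyl tensor with the nearest square.
For $\omega\in\Lambda^2V$, write
$$
W_\omega=3\omega^2\in\cW .
$$
For $\omega\neq0$ in the normal form \eqref{eqn:2.4}, put
$$
u=\frac{\alpha^2-\beta^2}{\sigma}\in[0,1],\qquad
c=\sqrt{\frac3{3+u^2}},\qquad
\theta=\frac{4u}{3+u^2}\in[0,1],\qquad a=(1+u^2)c^3 .
$$
We also put $\kappa=\tfrac{2\sqrt2}9$. By \eqref{eqn:1.1}, $\tr W_0^3=\kappa|W_0|^3$.

\begin{lemma}\label{lem:4.1}
Let $\omega\ne0$ be in normal form, and let $f=|W_\omega|$. Then
\begin{equation}\label{eqn:4.1}
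f^2=\tfrac32(3+u^2)\sigma^2,\qquad \tr W_\omega^3=\kappa af^3,\qquad
\xi(W_\omega)=\theta f^2e,
\end{equation}
and $a\le1+\tfrac3{10}\theta^2$. If $G\in\cW$ satisfies $G\omega=0$, then
\begin{gather}
\langle W_\omega,G\rangle=0,\qquad \tr(W_\omega^2G)=0,\qquad
\langle X_vW_\omega,G\rangle=0\quad\text{for all }v\in V,\label{eqn:4.2}\\
\tr(W_\omega G^2)\le\tfrac14\kappa cf\big(|G|^2+u\langle\xi(G),e\rangle\big).\label{eqn:4.3}
\end{gather}
\end{lemma}

\begin{proof}
In components,
$(W_\omega)_{ABCD}=\omega_{AB}\omega_{CD}+\omega_{AC}\omega_{BD}+\omega_{AD}\omega_{BC}$.
Regard a real $\eta\in S^2$ as a symmetric matrix, so that
$\overline\eta=\epsilon\eta\epsilon^{\mathsf T}$. Then \eqref{eqn:2.1} gives
$W_\omega\eta=\langle\omega,\eta\rangle\omega+2\omega\overline\eta\omega$, where the
last term is a matrix product. Put $\mu=(\alpha,-\alpha,\beta,-\beta)$. Since
$\omega\epsilon=-\sqrt{-1/2}\,\diag(\mu)$, we obtain
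\begin{equation}\label{eqn:4.4}
(W_\omega\eta)_{AB}=\langle\omega,\eta\rangle\omega_{AB}-\mu_A\mu_B\eta_{AB}.
\end{equation}
Thus $W_\omega$ acts on the span of $z_1z_2$ and $z_3z_4$ by the matrix
$\left(\begin{smallmatrix}2\alpha^2&\alpha\beta\\ \alpha\beta&2\beta^2\end{smallmatrix}\right)$.
Its other eigenvalues are $-\alpha^2,-\beta^2,\alpha\beta,-\alpha\beta$, each twice.
Therefore
$$
f^2=6(\alpha^4+\alpha^2\beta^2+\beta^4),\qquad
\tr W_\omega^3=6\sigma(\alpha^4+\beta^4).
$$
The vector $\xi(W_\omega)$ is fixed by the maximal torus, so it is a multiple of $e$.
From $W_\omega=-6h^2$ we get
$\langle X_eW_\omega,W_\omega\rangle=6(\alpha^4-\beta^4)$. These formulas give
\eqref{eqn:4.1}, together with $\sigma=\tfrac32\kappa cf$. Next,
\begin{equation}\label{eqn:4.5}
a^2=1+\tfrac9{16}\theta^2+\tfrac{(9-u^2)(3+u^2)}{256}\theta^4
\le1+\tfrac9{16}\theta^2+\tfrac18\theta^4\le\big(1+\tfrac3{10}\theta^2\big)^2 .
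\end{equation}

For arbitrary $G,G'\in\cW$, formula \eqref{eqn:4.4} shows that
$$
\tr(W_\omega GG')=\langle G\omega,G'\omega\rangle
-\sum_{A,B,C,D}\mu_A\mu_BG_{ABCD}\overline{G'_{ABCD}} .
$$
By symmetry we may replace $\mu_A\mu_B$ by its average over the twelve ordered pairs
of slots. This gives
\begin{equation}\label{eqn:4.6}
\tr(W_\omega GG')=\langle G\omega,G'\omega\rangle
+\tfrac1{12}\langle(\cN-\cM^2)G,G'\rangle .
\end{equation}

Suppose now that $G\omega=0$. By \eqref{eqn:2.1}, $G$ is orthogonal to every product
$\omega\eta$. The tensors $W_\omega$, $X_v W_\omega$ and $\cN W_\omega$ are such
products, because $X_v$ and $\cN$ are derivations. Also $\cM W_\omega=0$. Taking
$G'=W_\omega$ in \eqref{eqn:4.6}, we obtain all three assertions of \eqref{eqn:4.2}.
Finally, take $G'=G$ and use $\cM^2\ge0$ and \eqref{eqn:2.5}:
$$
\tr(W_\omega G^2)\le\tfrac1{12}\langle\cN G,G\rangle
=\tfrac\sigma6\big(|G|^2+u\langle\xi(G),e\rangle\big).
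$$
This is \eqref{eqn:4.3}.
\end{proof}

\begin{lemma}\label{lem:4.2}
Every nonzero $W\in\cW$ satisfies
\begin{equation}\label{eqn:4.7}
\tr W^3\le\frac{2\sqrt2}9\Big(|W|^3+\frac{|\xi|^2}{3|W|}\Big).
\end{equation}
Equality holds if and only if $W$ is, up to a rotation, a positive multiple of $W_0$.
In that case $\xi=0$.
\end{lemma}

\begin{proof}
Consider the function $\Phi(W)=\tr W^3-\tfrac\kappa3|\xi(W)|^2$ on the unit sphere of
$\cW$. The tensor $W_0$ is invariant under $\mathrm{SO}(2)\times\mathrm{SO}(3)$, which
fixes no nonzero vector. Hence $\xi(W_0)=0$ and $\Phi(W_0/|W_0|)=\kappa$. Let $W$ be a
maximum point of $\Phi$, so that
$$
\tr W^3\ge\Phi(W)\ge\kappa>\tfrac3{10}.
$$
We shall prove that $W=W_\omega$ for a form $\omega$ with $\alpha=\beta$. The unit
tensors of this type form a single orbit, on which $\Phi=\kappa$ by \eqref{eqn:4.1}.
This orbit must then contain $W_0/|W_0|$, and the lemma follows.

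\vskip2mm\noindent
{\it Step 1: the nearest square.}
Let $\lambda_1\ge\dots\ge\lambda_{10}$ be the eigenvalues of $W$. They satisfy
$\sum\lambda_i=0$ and $\sum\lambda_i^2=1$. If $\lambda_1\le\tfrac12$, then
$$
0\le\sum_i\big(\tfrac12-\lambda_i\big)\big(\lambda_i+\tfrac15\big)^2=\tfrac3{10}-\tr W^3,
$$
which is impossible. Thus $\lambda_1>\tfrac12$.

Since $|W_\omega|^2\ge\tfrac92|\omega|^4$, some $\omega$ minimizes $|W-W_\omega|$. Put
$G=W-W_\omega$. Differentiation in $\omega$ shows that $\langle G,\omega\eta\rangle=0$
for all $\eta$, that is, $G\omega=0$. Write
$$
f=|W_\omega|,\qquad y=|G|^2=1-f^2 .
$$
A unit eigenvector $\eta$ for $\lambda_1$ satisfies
$\langle W,W_\eta\rangle=3\lambda_1$ and $|W_\eta|^2\le6$. Comparing $W_\omega$ with
the positive multiples of $W_\eta$, we find $f^2\ge\tfrac32\lambda_1^2>\tfrac38$. In
particular,
\begin{equation}\label{eqn:4.8}
\tfrac35<f\le1,\qquad 0\le y<\tfrac58 .
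\end{equation}
After a rotation we may assume that $\omega$ is in normal form. Put
$\chi=\langle\xi(G),e\rangle$. By \eqref{eqn:2.2} and Lemma~\ref{lem:4.1},
\begin{equation}\label{eqn:4.9}
\xi=\theta f^2e+\xi(G),\qquad |\chi|\le|\xi(G)|\le y .
\end{equation}

\vskip2mm\noindent
{\it Step 2: the critical point equation.}
The Lagrange multiplier rule, with the multiplier determined by the direction $W$,
gives for every $H\in\cW$
$$
\tr(W^2H)=\big(\Phi(W)-\tfrac\kappa9|\xi|^2\big)\langle W,H\rangle
+\tfrac{4\kappa}9\langle X_\xi W,H\rangle .
$$
Take $H=W_\omega$. By Lemma~\ref{lem:4.1},
\begin{gather*}
\langle W,W_\omega\rangle=f^2,\qquad
\langle X_\xi W,W_\omega\rangle=\theta f^2\langle\xi,e\rangle,\\
\tr(W^2W_\omega)=\tr W_\omega^3+\tr(W_\omega G^2)
\le\kappa af^3+\tfrac14\kappa cf(y+u\chi).
\end{gather*}
Divide by $\kappa f^2$ and use $\Phi(W)\ge\kappa$, \eqref{eqn:4.9} and the bound for
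$a$. The result is
\begin{equation}\label{eqn:4.10}
1+\tfrac19\theta^2f^2(4-f^2)+\tfrac29\theta(2-f^2)\chi-\tfrac19y^2
\le\big(1+\tfrac3{10}\theta^2\big)f+\frac{c(y+u\chi)}{4f}.
\end{equation}

\vskip2mm\noindent
{\it Step 3: the inequality \eqref{eqn:4.10} forces $\theta=y=0$.}
We have $\theta=\tfrac43uc^2$ and $\tfrac{\sqrt3}2\le c\le1$. On $[\tfrac35,1]$ the
concave function $f(2-f^2)$ is at least $\tfrac{123}{125}$. Hence
$$
\frac{cu}{4f}=\frac{3\theta}{16cf}\le\frac{\sqrt3\,\theta}{8f}\le\tfrac29\theta(2-f^2).
$$
So \eqref{eqn:4.10} remains true when $\chi$ is replaced by its lower bound $-y$. Using
also $c(1-u)\le1-\tfrac34\theta$ and $1-f=y/(1+f)$, we arrive at
\begin{equation}\label{eqn:4.11}
\big(\tfrac1{30}-\tfrac y{20}\big)\theta^2+y\,p(\theta)\le0,
\end{equation}
where
$$
p(\theta)=\frac{\theta^2}{20}+\frac{10+3\theta^2}{10(1+f)}-\frac29\theta(1+\theta)
-\frac y9(1+\theta)^2-\frac{4-3\theta}{16f}.
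$$

Fix $f$ and regard $p$ as a quadratic polynomial in $\theta$. Since
$$
\frac3{10(1+f)}=\frac3{20}+\frac{3y}{20(1+f)^2}\le\frac3{20}+\frac y9,
$$
its leading coefficient is at most $\tfrac15-\tfrac29<0$. Thus $p$ is concave, and it
suffices to examine the endpoints of $[0,1]$. By \eqref{eqn:4.8},
$$
p(0)=\frac1{1+f}-\frac y9-\frac1{4f}\ge\frac12-\frac5{72}-\frac5{12}=\frac1{72}.
$$
At the other endpoint,
$$
p(1)=\frac1{20}-\frac89+\frac{13}{10(1+f)}+\frac49f^2-\frac1{16f}.
$$
On $[\tfrac35,1]$ the derivative of this expression in $f$ is at least
$\tfrac8{15}-\tfrac{65}{128}>0$. Its value at $f=\tfrac35$ is $\tfrac{53}{1800}>0$.
Hence $p>0$ on $[0,1]$. Since also $\tfrac1{30}-\tfrac y{20}>0$, inequality
\eqref{eqn:4.11} gives $\theta=y=0$. That is, $W=W_\omega$ with $\alpha=\beta$.
\end{proof}

\begin{remark}\label{rem:4.1}
{\rm The same argument, without the term in $\xi$, gives $\tr W^3\le|W|^3/\sqrt6$ on
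$\cW$. The optimal constant in this inequality is discussed in \cite{BCDM}. By
\eqref{eqn:4.5} we have $a\le\tfrac{3\sqrt3}4$, with equality at $u=1$, and
$\tfrac{3\sqrt3}4\kappa=1/\sqrt6$. Also $c(1+u)\le\sqrt3$. At a maximum point of
$\tr W^3$ on the unit sphere, Steps 1 and 2 therefore give
$\tfrac{3\sqrt3}4(1-f)\le\tfrac{\sqrt3}{4f}(1-f^2)$. Since $f>\tfrac35$, this forces
$f=1$, and the maximum is $1/\sqrt6$. So $\tfrac{32}3$ is exactly the threshold that
\eqref{eqn:2.6} yields without Lemma~\ref{lem:2.2}.}
\end{remark}

\noindent
{\bf Proof of Theorem~\ref{thm:1.2}.}
Since $6\kappa=8/\sqrt{18}$, Lemma~\ref{lem:4.2} gives
\begin{equation}\label{eqn:4.12}
F(W)\ge8\Big(1-\frac{|W|}{\sqrt{18}}\Big)\Big(s^2+\tfrac13|\xi|^2\Big).
\end{equation}
This also holds where $W=0$. Inserting it into \eqref{eqn:3.6} proves \eqref{eqn:1.2}.

Suppose that equality holds in \eqref{eqn:1.2}. Then equality holds in
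\eqref{eqn:3.6}, and in \eqref{eqn:4.12} at every point. By Lemma~\ref{lem:4.2}, at
each point $W$ is a nonnegative multiple of $W_0$ in a suitable orthonormal frame, and
$\xi\equiv0$. Proposition~\ref{prop:3.1} now gives $s|T|^2\equiv0$. Hence
$\nabla s=0$, and $s$ is constant.

If $s=0$, then $M^5$ has constant curvature $1$. If $s>0$, then $T=0$, and
\eqref{eqn:2.6} becomes $8s=6\kappa s^{3/2}$, so $s=18$. In this case $M^5$ is locally
symmetric and has the same curvature tensor as $\mathbb S^2\times\mathbb S^3$. By
Cartan's theorem, its universal cover is isometric to that product.

Conversely, for both models the two sides of \eqref{eqn:1.2} vanish.
\qed

\vskip2mm\noindent
{\bf Proof of Theorem~\ref{thm:1.1}.}
If $|W|^2\le18$, then the left side of \eqref{eqn:1.2} is nonpositive and the right
side is nonnegative. Equality therefore holds, and Theorem~\ref{thm:1.2} gives the
conclusion.
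\qed

\begin{thebibliography}{99}

\bibitem{BCDM} L. Branca, G. Catino, D. Dameno and P. Mastrolia,
\emph{Rigidity of Einstein manifolds with positive Yamabe invariant},
Ann. Global Anal. Geom. (2025).

\bibitem{Catino} G. Catino, \emph{Integral pinched shrinking Ricci solitons},
Adv. Math. \textbf{303} (2016), 279--294.

\bibitem{DeSmet} P.-J. De Smet, \emph{Black holes on cylinders are not algebraically special},
Class. Quantum Grav. \textbf{19} (2002), 4877--4895.

\bibitem{FH} W. Fulton and J. Harris, \emph{Representation Theory: A First Course},
Grad. Texts in Math. 129, Springer, 1991.

\bibitem{GJL} J. Ge, K. Jia and F. Li,
\emph{The sharp first gap for minimal submanifolds in spheres}, arXiv:2611.08126.

\bibitem{GL} M. Gursky and C. LeBrun,
\emph{On Einstein manifolds of non-negative sectional curvature},
Ann. Global Anal. Geom. \textbf{17} (1999), 315--328.

\bibitem{Hamilton} R. Hamilton, \emph{Four-manifolds with positive curvature operator},
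J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{HV} E. Hebey and M. Vaugon,
\emph{Effective $L_p$ pinching for the concircular curvature},
J. Geom. Anal. \textbf{6} (1996), 531--553.

\bibitem{HSY} Z. Hu, L. Sun and J. Yin,
\emph{Sharp scalar and Ricci curvature pinching theorems for Lagrangian submanifolds
in the homogeneous nearly K\"ahler six-sphere}, arXiv:2609.23470.

\bibitem{IS} M. Itoh and H. Satoh,
\emph{Isolation of the Weyl conformal tensor for Einstein manifolds},
Proc. Japan Acad. Ser. A \textbf{78} (2002), 140--142.

\bibitem{JP} I. Jack and L. Parker,
\emph{Linear independence of renormalisation counterterms in curved space-times of
arbitrary dimensionality}, J. Math. Phys. \textbf{28} (1987), 1137--1139.

\bibitem{LSY} Y. Luo, L. Sun and J. Yin,
\emph{A sharp pinching theorem for closed minimal Legendrian submanifolds in the unit sphere},
arXiv:2610.18536.

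\bibitem{Poljsak} K. Poljsak,
\emph{Towards finding the second best Einstein metric in low dimensions},
Ph.D. thesis, Universit\"at M\"unster, 2022.

\bibitem{Singer} M. Singer,
\emph{Positive Einstein metrics with small $L^{n/2}$-norm of the Weyl tensor},
Differential Geom. Appl. \textbf{2} (1992), 269--274.

\bibitem{Strichartz} R. Strichartz,
\emph{Linear algebra of curvature tensors and their covariant derivatives},
Canad. J. Math. \textbf{40} (1988), 1105--1143.

\bibitem{Tran} H. Tran, \emph{On closed manifolds with harmonic Weyl curvature},
Adv. Math. \textbf{322} (2017), 861--891.

\bibitem{Yano} K. Yano, \emph{On harmonic and Killing vector fields},
Ann. of Math. \textbf{55} (1952), 38--45.

\end{thebibliography}

\end{document}
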